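\documentclass{amsart}
\usepackage{amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\mathcal G}

\begin{document}

\title{On the boundary Harnack principle in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the Carnot groups of step at most three in which the boundary Harnack principle holds for all $C^{1,\alpha}$ domains, and we show that in step two the optimal regularity of the boundary is $C^{1,\mathrm{Dini}}$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we ask how regular a domain in a Carnot group must be for the boundary Harnack principle to hold up to its characteristic points. For the Laplacian in $\R^n$ the answer is known. The principle holds in Lipschitz domains \cite{An,Da,W}, and in H\"older domains by the work of Ba\~nuelos, Bass and Burdzy \cite{BB,BBB}; see \cite{DS2} for an analytic proof. Aikawa \cite{Ai2,Ai3} extended it to graphs with a Dini modulus of continuity and studied the sharpness of this condition.

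For sub-Laplacians, Capogna and Garofalo \cite{CG} proved the principle in domains that are NTA for the Carnot--Carath\'eodory distance, and it also holds in inner uniform domains \cite{LS,BM}. Monti and Morbidelli verified the NTA property for $C^{1,1}$ domains in step two \cite{MM1} and for smooth noncharacteristic domains \cite{MM2}. This approach does not reach $C^{1,\alpha}$ domains in step two, or general smooth domains in step three, since these can have cusps in the intrinsic metric. An example is $\{t>|z|^{1+\alpha}\}$, $\alpha<1$, in the Heisenberg group. To our knowledge the validity of the principle was open in both cases.

Let $G$ be a Carnot group with Lie algebra $\g=V_1\oplus\dots\oplus V_s$. We fix a scalar product for which the layers are orthogonal, and identify $G$ with $\g$ by the map $Y\mapsto e^Y$. Regularity of domains is meant in the Euclidean sense. Given an orthonormal basis $X=(X_1,\dots,X_m)$ of $V_1$, viewed as left invariant vector fields, we set
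$$\Delta u=\sum X_i^2u,\qquad Lu=\sum X_i(a_{ij}X_ju),$$
where $(a_{ij})$ is bounded, measurable and uniformly elliptic.

Let $S^1_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the norm $\|u\|_{L^2}+\|Xu\|_{L^2}$. For $U$ open, we say that $u$ \emph{vanishes on} $\p\Omega\cap U$ if $\zeta u\in S_0^1(\Omega)$ for all $\zeta\in C_c^\infty(U)$. The \emph{boundary Harnack principle} holds for $L$ in a bounded domain $\Omega$ if for all $U'\Subset U$ and $p_0\in\Omega$ there is $C$ such that
$$\frac uv\le C\,\frac uv(p_0)\quad\text{in }\Omega\cap U'$$
for all positive solutions $u,v$ in $\Omega$ that vanish on $\p\Omega\cap U$.

Following Agrachev and Sarychev \cite{AS}, we call $G$ \emph{medium-fat} if
$$\g=V_1+V_2+[Y,V_2]\qquad\text{for every }Y\in V_1\setminus\{0\}.$$
Groups of step two are medium-fat, and the Engel group is not. A medium-fat example of step three has $V_1=V_2=\R^3$, $V_3=\R$, $[Y,Y']=Y\times Y'$ and $[Y,Z]=MY\cdot Z$, with $M$ invertible and trace free.

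\begin{thm}\label{T1}
Assume that $s\le3$, or more generally that $[\g,\g]$ is abelian.

(a) If $G$ is medium-fat, the boundary Harnack principle holds for $\Delta$ in every bounded $C^{1,\alpha}$ domain, for every $\alpha>0$.

(b) If $G$ is not medium-fat, it fails for $\Delta$ in some bounded $C^\infty$ domain.
\end{thm}

In step two we find the exact threshold. By a \emph{modulus} we mean a continuous nondecreasing function $\omega>0$ on $(0,\infty)$, with $\omega(0^+)=0$ and $\omega(r)/\sqrt r$ nonincreasing.

\begin{thm}\label{T2}
Let $s=2$ and let $\omega$ be a modulus.

(a) If $\int_0^1\omega(r)\,dr/r<\infty$, the boundary Harnack principle holds for every $L$ in every bounded $C^{1,\omega}$ domain.

(b) If $\int_0^1\omega(r)\,dr/r=\infty$, it fails for $\Delta$ in some bounded $C^{1,\omega}$ domain.
\end{thm}

In particular the principle fails in some Lipschitz, and even $C^1$, domains of the Heisenberg group. Both counterexamples consist of a single pair of bounded harmonic functions with unbounded quotient.

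Section 2 contains four lemmas, which reduce the positive results to a decay estimate for subsolutions. We prove Theorem \ref{T1} in Section 3 and Theorem \ref{T2} in Section 4. Section 5 contains some consequences for other groups.

\section{Four lemmas}

Let $d$ be the Carnot--Carath\'eodory distance and $B_r(p)$ its balls, so that $|B_r|=cr^Q$. The distance $d(p,pe^Y)$ is comparable to $\sum|Y_j|^{1/j}$, where $Y_j$ is the component of $Y$ in $V_j$. On bounded sets the Euclidean distance is at most $Cd$.

We use the Poincar\'e inequality on balls \cite{J} and the De Giorgi--Moser theory for $L$ \cite{CDG}: nonnegative subsolutions in $B_{2r}$ are bounded in $B_r$ by a multiple of their $L^2$ average, and the Harnack and weak Harnack inequalities hold on balls with scale invariant constants. In particular, if $z\le1$ is a subsolution in $B_{4r}$, then
\begin{equation}\label{growth}
|\{z\le1-\kappa\}\cap B_r|\ge\kappa|B_r|\quad\Longrightarrow\quad z\le1-c(\kappa)\ \text{ in }B_r.
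\end{equation}
Also, a lower bound for a positive supersolution propagates along a Harnack chain with the loss of a fixed factor for each ball. Finally, if $v>0$ is a supersolution in an open set $O$, testing with $\varphi^2/v$ and using Fatou's lemma gives
\begin{equation}\label{log}
\int\varphi^2|X\log v|^2\le C\int|X\varphi|^2,\qquad\varphi\in S^1_0(O).
\end{equation}

A function $z\ge0$ is \emph{admissible} in $U$, and \emph{carried} by the open set $O$, if it is a continuous subsolution in $O\cap U$, vanishes on $\p O\cap U$, and equals $0$ outside $O$. Such a function is a locally bounded subsolution in $U$. If $B_{4r}(p)\subset U$, we call $B_r(p)$ \emph{flat} for $z$ when
$$z(p)>(1-\eps_0)\sup_{B_{4r}(p)}z.$$
Here $\eps_0>0$ is small, depending only on $G$ and the ellipticity constants.

The first lemma is a Harnack inequality with an exceptional set, of the kind found in \cite{Ai1} and \cite[Lemma 2.1]{DS2}.

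\begin{lem}\label{l1}
Let $B_r(p)$ be flat for a function carried by $O$, and let $v>0$ solve $Lv=0$ in an open set $\Omega$. For $g\in G$ with $g(O\cap B_{2r}(p))\subset\Omega$, let $\mu(g)$ be a median of $q\mapsto\log v(gq)$ on $O\cap B_r(p)$. Then
$$\big|\{q\in O\cap B_r(p):\ |\log v(gq)-\mu(g)|\le C\}\big|>(1-2^{-Q-1})|B_r|.$$
For two such elements with $d(gp,g'p)\le r/2$, we have $|\mu(g)-\mu(g')|\le 2C$.
\end{lem}

We call a set $S$ \emph{$(N,\theta)$-thin} if
$$z(p)\le e^{-4N}\sup_{B_\theta(p)}z$$
for all $p$ and all $z$ admissible in $B_\theta(p)$ and carried by a subset of $S$. The second lemma is a form of the iterations in \cite{CFMS,BB,DS1}.

\begin{lem}\label{l2}
Let $N_j=2^jN_0$ with $N_0\ge1$, and let $\sum_{j\ge0}\theta_j<R$. Let $\Omega$ be open and $p\in\Omega$. In $\Omega\cap B_R(p)$, let $u$ be a subsolution and $v>0$ a supersolution, both continuous and vanishing on $\p\Omega\cap B_R(p)$.

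(a) If $\{u>e^{N_j}\}$ is $(N_j,\theta_j)$-thin for all $j$, then $u(p)\le2e^{N_0}$.

(b) If $u\le1$ and $\{v<e^{-N_j}\}$ is $(N_j,\theta_j)$-thin for all $j$, then $u(p)\le2e^{N_0}v(p)$.
\end{lem}

In the last two lemmas $s\ge2$ and $\Omega=\{\rho>0\}$ is a bounded domain, with $\rho\in C^{1,\omega}$ and $D\rho\ne0$ on $\p\Omega$. We let $v>0$ solve $Lv=0$ in $\Omega$ with $v(p_0)=1$, and set
$$S_N:=\{p\in\Omega:\ |\log v(p)|>N\}.$$
Constants may now depend on $\Omega$, $\omega$ and $p_0$, but never on $v$.

\begin{lem}\label{l3}
Let $\sigma$ be small and $\rho(p),\rho(p')\ge\sigma\omega(\sigma)$. Then

(a) $|\log v(p)|\le C\omega(\sigma)\sigma^{1-s}$;

(b) $|\log v(p)-\log v(p')|\le C\log(1/\sigma)$ if $d(p,p')\le c\sigma$.
\end{lem}

\begin{lem}\label{l4}
Let $h,r$ be small. Assume that $|\log v|\le N/2$ in $\{\rho>h\}$, and that $N\ge C(1+hr^{-s})$ with $C$ large. Then no ball of radius $r$ is flat for a function carried by a subset of $S_N$.
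\end{lem}

By Lemma \ref{l2}, the boundary Harnack principle follows once we find a function $\theta$, independent of $v$, such that
\begin{equation}\label{goal}
S_N\text{ is $(N,\theta(N))$-thin for large $N$},\qquad\sum_j\theta(2^j)<\infty.
\end{equation}
Indeed, normalize $u(p_0)=v(p_0)=1$ and take for $N_0$ a large power of $2$. Part (a) and \eqref{goal} for $u$ give $u\le2e^{N_0}$ in a fixed neighborhood of $\overline{U'}$. Part (b) then gives $u\le4e^{2N_0}v$ in $\Omega\cap U'$.

\begin{proof}[Proof of Lemma \ref{l1}]
Let $z$ be the function in the statement, with $\sup_{B_{4r}}z=1$, and set
$$w=\log\frac{1+\eps_0}{1+\eps_0-z},\qquad\bar w=\fint_{B_{2r}}w.$$
Then $w\ge0$ is a subsolution, and $r^2\fint_{B_{2r}}|Xw|^2\le C$ by \eqref{log} applied to $1+\eps_0-z$. Local boundedness and the Poincar\'e inequality give
$$\log\frac1{2\eps_0}\le w(p)\le C(1+\bar w),$$
so $\bar w$ is large when $\eps_0$ is small. The function $\psi=\min\{w/\bar w,1\}$ vanishes on $\p O\cap B_{4r}$ and outside $O$, and
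\begin{equation}\label{psi}
\fint_{B_{2r}}(1-\psi)^2+r^2|X\psi|^2\le C\bar w^{-2}.
\end{equation}

The function $\tilde v=v(g\,\cdot)$ solves in $O\cap B_{2r}$ an equation with the same ellipticity constants. We apply \eqref{log} to it, with $\varphi$ the product of $\psi$ and a cutoff, and find $r^2\fint_{B_r}\psi^2|X\log\tilde v|^2\le C$. For $M$ large let
$$f=\psi\min\{M^{-1}(\log\tilde v-\mu(g))^+,1\}.$$
By \eqref{log}, multiplication by the second factor is bounded on $S_0^1(O\cap B_{2r})$. Hence $f$, extended by $0$, is a Sobolev function in $B_r$. It vanishes on half of $B_r$, so
$$\fint_{B_r}f^2\le Cr^2\fint_{B_r}|Xf|^2\le C(\bar w^{-2}+M^{-2}).$$
In view of \eqref{psi}, the sets $B_r\setminus O$ and $\{\log\tilde v\ge\mu(g)+M\}$ occupy an arbitrarily small fraction of $B_r$. The set $\{\log\tilde v\le\mu(g)-M\}$ is treated in the same way, and the first claim follows.

The balls $B_r(gp)$ and $B_r(g'p)$ have measure at least $2^{-Q}|B_r|$ in common. Thus at some point $\log v$ is within $C$ of both medians.
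\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
(a) Suppose $u(q)>2e^{N_j}$. Thinness, applied to $(u-e^{N_j})^+$, gives a point of $B_{\theta_j}(q)$ where $u>e^{5N_j}\ge2e^{N_{j+1}}$. If the claim fails, we start at $p$ and find that $u^+$ is unbounded on a compact subset of $B_R(p)$. This is impossible.

(b) Set $M_0=e^{N_0}$, $M_{j+1}=M_j+e^{-N_{j+1}}$, $R_j=R-\sum_{i<j}\theta_i$ and $z_j=(u-M_jv)^+$. We claim that $z_j=0$ in $B_{R_j}(p)\cap\{v\ge e^{-N_j}\}$. This is clear for $j=0$. If it holds for $j$, thinness gives
$$z_j\le e^{-4N_j}=e^{-2N_{j+1}}\quad\text{in }B_{R_{j+1}}(p).$$
So $z_j\le e^{-N_{j+1}}v$ at the points of this ball where $v\ge e^{-N_{j+1}}$, which is the claim for $j+1$. We conclude because $v(p)>0$ and $M_j\le2e^{N_0}$.
\end{proof}

For the remaining proofs we note that if $p$ is close to $\p\Omega$, there is $E\in\g$ with $|E|\le C$ such that, for $q\in B_c(p)$ and $\tau,\tau'\in[0,c]$,
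\begin{equation}\label{lift}
\rho(e^{\tau E}q)\ge\rho(q)+\tau,\qquad d(e^{\tau E}q,e^{\tau'E}q)\le C|\tau-\tau'|^{1/s}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{l3}]
Let $h=\sigma\omega(\sigma)$ and $a=|X\rho(p)|$. In $B_{3\sigma}(p)$ we have $|X\rho-X\rho(p)|\le C_0\omega(\sigma)$, with $C_0\ge1$. There are two cases.

(i) If $a\le2C_0\omega(\sigma)$, then $B_{c\sigma}(p)\subset\Omega$.

(ii) Otherwise, there is a unit vector $Y\in V_1$ such that $Y\rho\ge a/2$ and $|X\rho|\le3a/2$ in $B_{3\sigma}(p)$.

For (a) we may assume $\rho(p)=h$. In case (i) we translate the ball as in \eqref{lift}, and reach $\{\rho\ge2h\}$ by a chain of $Ch\sigma^{-s}$ balls. In case (ii) the ball $B_{h/(2a)}(p)$ lies in $\Omega$, and $\rho\ge17h/16$ at $pe^{hY/(8a)}$. In both cases $\rho$ increases by a factor of at least $17/16$, while $\log v$ changes by at most $C\omega(\sigma)\sigma^{1-s}$. We repeat this until we reach a fixed compact subset of $\Omega$. Since $\omega(r)/\sqrt r$ is nonincreasing, the successive bounds decrease geometrically, and (a) follows.

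Part (b) is clear in case (i). In case (ii), the balls of radius $c(h+\xi)$ centered at $pe^{\xi Y}$ and $p'e^{\xi Y}$ lie in $\Omega$ for $0\le\xi\le\sigma$. So $\log v$ changes by at most $C\log(1/\sigma)$ along each of these two segments. By scaling, if $d(p,p')/\sigma$ is small then so is $d(pe^{\sigma Y},p'e^{\sigma Y})/\sigma$. The Harnack inequality then compares the two endpoints.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
We stack translates of a ball, as is done with cubes in \cite{DS2}. Suppose $B_r(p)$ is flat for a function carried by $O\subset S_N$. Then $\rho(p)\le h$, and by \eqref{lift} Lemma \ref{l1} applies to $g=e^{\tau E}$ for $0\le\tau\le h$. The median has absolute value at least $N-C$ at $\tau=0$, and at most $N/2$ at $\tau=h$. It changes by at most $C(1+hr^{-s})$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Part (a) is classical for $s=1$, and for $s=2$ it is contained in Theorem \ref{T2}. Steps 1--3 below prove \eqref{goal} for $s=3$, and Step 4 proves part (b).

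The idea in Steps 1--3 is the following. A subsolution that decays slowly reveals a passage in $\Omega$ between two points at a definite horizontal distance. Going back and forth through translates of this passage produces a motion in the third layer, which leads quickly to the interior.

We may assume $\alpha\le1/2$, and we take $\omega(r)=r^\alpha$. Fix an integer $J$ so large that $\eps:=(1/2-\alpha/8)/J<\alpha^2/24$. For $N$ large set
$$R=N^{-\alpha/8},\qquad K=N^\eps,\qquad\Gamma=K^3N/R,\qquad h_1=N^{-(1+\alpha)/2}.$$
Then $R=K^JN^{-1/2}$, and Lemma \ref{l3} gives
\begin{equation}\label{top}
|\log v|\le CN^{1-\alpha/2}\quad\text{in }\{\rho\ge h_1\}.
\end{equation}
Let $\pi:G\to V_1$ be the projection on the first layer. It is a $1$-Lipschitz homomorphism. Given a point $p$, we write $\delta(q)=|\pi(q)-\pi(p)|$.

\medskip

\noindent\textbf{Claim.} \emph{Let $N^{-1/2}\le\ell\le R$, and let $O\subset S_N\cap B_R(p)\cap\{\delta<\ell\}$ be open, with $p\in O$. If $0\le y\le1$ is harmonic in $O$ and vanishes on $\p O\cap\{\delta<3\ell/4\}$, then $y(p)\le e^{-\Gamma\ell^2}$.}

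\medskip

\textit{Step 1.} We show that the Claim implies \eqref{goal}. Let $\Phi(\ell)$ be the least number such that $z(p)\le\Phi(\ell)\sup_{B_\ell(p)}z$ for all $p$ and all $z$ admissible in $B_\ell(p)$ and carried by a subset of $S_N$. By \eqref{top}, Lemma \ref{l4} applies with $h=h_1$ and $r=CN^{-1/2-\alpha/6}$. Iterating its conclusion we get
\begin{equation}\label{base}
\Phi(N^{-1/2})\le\exp(-cN^{\alpha/6})\le\exp(-c\Gamma K^{-2}N^{-1}).
\end{equation}
Next we prove that
\begin{equation}\label{rec}
\Phi(K\ell)\le\Phi(\ell)^{cK^2}+e^{-\Gamma\ell^2},\qquad N^{-1/2}\le\ell\le R/K.
\end{equation}

Let $z\le1$ be admissible in $B_{K\ell}(p)$ and carried by $O'\subset S_N$, with $p\in O'$. Set $O=O'\cap B_{K\ell/2}(p)\cap\{\delta<\ell\}$. Take a cutoff $0\le\chi\le1$ that equals $0$ for $\delta\le3\ell/4$ and $1$ for $\delta\ge7\ell/8$. Let $y$ be the harmonic function in $O$ with $y-\chi z\in S^1_0(O)$. The Claim gives $y(p)\le e^{-\Gamma\ell^2}$. The function $z'=(z-y)^+1_O$ is admissible in $B_{K\ell/2}(p)$ and carried by $O$.

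We write points of $O$ as $q=pe^ne^Y$, with $n\in V_2\oplus V_3$, $Y\in V_1$ and $|Y|<\ell$. If $q,q'\in O$ and $d(q,q')<\ell$, then
$$e^{n'-n}=e^Y(q^{-1}q')e^{-Y'}\in B_{3\ell}(0),$$
because $V_2\oplus V_3$ is abelian. So the component of $n'-n$ in $V_j$ is at most $C\ell^j$. Consequently, $i$ steps of length less than $\ell$ between points of $O$, starting from $p$, stay in $B_{C\sqrt i\,\ell}(p)$. We can therefore apply the definition of $\Phi(\ell)$ to $z'$ at least $cK^2$ times, and \eqref{rec} follows.

Let $\ell_j=K^jN^{-1/2}$. From \eqref{base} and \eqref{rec} we obtain inductively $\Phi(\ell_j)\le\exp(-c_j\Gamma K^{-2}\ell_j^2)$ for $j\le J$, with $c_j>0$ independent of $N$. Hence $\Phi(R)\le\exp(-cKNR)$. This gives \eqref{goal} with $\theta(N)=R+C/K\le CN^{-\eps}$.

\medskip

\textit{Step 2.} Suppose that the Claim fails. Set
$$k=\Gamma\ell^2\ge N^{3\eps},\qquad r=c_0\ell/k=c_0/(\Gamma\ell),$$
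with $c_0$ small, so that $N^{-2}\le r\le N^{-1/2}$. We show that there are two balls $B_r(q_0)$, $B_r(q_1)$, each flat for a function carried by $O$, such that
\begin{equation}\label{pair}
|\pi(q_1)-\pi(q_0)|\ge\ell/4,\qquad|\mu_0(g)-\mu_1(g)|\le3k\quad\text{whenever }gO\subset\Omega.
\end{equation}
Here $\mu_0,\mu_1$ are the medians of Lemma \ref{l1} for the two balls.

For $F\subset O$, let $\Gr F\in S^1_0(O)$ solve $-\Delta(\Gr F)=1_F$. Comparison with a quadratic function of one horizontal coordinate gives $0\le\Gr F\le1$.

If $y(q)>0$ and $B_r(q)$ is not flat for $y$, then $y>(1+\eps_0)y(q)$ somewhere in $B_{4r}(q)$. Since $y\le1$ and $y(p)>e^{-k}$, starting from $p$ we reach a flat ball $B_r(q_0)$ in at most $Ck$ steps. We have $y(q_0)>e^{-k}$, and $\delta(q_0)\le\ell/20$ if $c_0$ is small. Let $\kappa\le1/6$ be small, depending only on $G$. By \eqref{growth}, if $\eps_0$ is small enough, the set
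$$A_0=\Big\{q\in B_r(q_0):\ y(q)>(1-\kappa)\sup_{B_{4r}(q_0)}y\Big\}$$
has measure at least $(1-\kappa)|B_r|$.

Let $y'=\Gr A_0$, and let $\chi$ now be a cutoff equal to $1$ for $\delta\le0.45\ell$ and to $0$ for $\delta\ge0.55\ell$. We test the equation for $y'$ with $\chi y$ and the equation for $y$ with $\chi y'$. Using the Caccioppoli inequality we get
$$cr^Qe^{-k}\le\int_{A_0}y=\int X\chi\cdot(y\,Xy'-y'\,Xy)\le C\ell^{-2}\sup_{\{0.4\ell<\delta<0.6\ell\}}y'.$$
So $y'>e^{-2k}$ at a point of this shell. The function $y'$ is admissible in $\{\delta>\ell/10\}$. As before we find a ball $B_r(q_1)$, flat for $y'$, with $\delta(q_1)\ge0.3\ell$. Moreover $y'\ge e^{-2k}/2$ on a set $A_1\subset B_r(q_1)$ of measure at least $(1-\kappa)|B_r|$.

Now let $F_i\subset O\cap B_r(q_i)$ be any sets of measure at least $|B_r|/3$. We check that
\begin{equation}\label{green}
\int_{F_0}\Gr F_1=\int_{F_1}\Gr F_0\ge e^{-3k}.
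\end{equation}
Let $f\in S^1_0(B_{2r}(q_0))$ solve $-\Delta f=1_{F_0}$. Then $f\le Cr^2$, and $f\ge cr^2$ in $B_r(q_0)$. The comparison principle in $O\cap B_{2r}(q_0)$ gives
$$\Gr F_0\ge f-Cr^2\Big(1-y\big/\sup_{B_{4r}(q_0)}y\Big).$$
For $\kappa$ small this implies $\Gr F_0\ge cr^2$ in $A_0$. By the maximum principle $\Gr F_0\ge cr^2y'$ in $O$. Since $|F_1\cap A_1|\ge|B_r|/6$, we obtain \eqref{green}.

If $gO\subset\Omega$, then $\tilde v=v(g\,\cdot)$ is harmonic in $O$. Choose for $F_0$ the part of $O\cap B_r(q_0)$ where $\log\tilde v\ge\mu_0(g)$, and for $F_1$ the part of $O\cap B_r(q_1)$ where $\log\tilde v\le\mu_1(g)$. The maximum principle gives $\tilde v\ge e^{\mu_0(g)}\Gr F_0$. Integrating over $F_1$ we find $\mu_1(g)\ge\mu_0(g)-3k$. Since \eqref{green} is symmetric, \eqref{pair} follows.

\medskip

\textit{Step 3.} We reach a contradiction. Since $O\subset S_N$, Lemma \ref{l1} shows that $|\mu_0|\ge N-C$ at the identity. We prove that this value is $o(N)$.

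Say that $g$ has \emph{height} $h\ge0$ if $\rho(gq)\ge\rho(q)+h$ for all $q\in O$. By \eqref{top}, $|\mu_0(g)|\le CN^{1-\alpha/2}$ when $g$ has height $h_1$. For $h\le2h_1$ set
$$\sigma_h=\max\{r,h^{1/(1+\alpha)}\},\qquad\text{so that}\quad h\sigma_h^{-2}\le r^{\alpha-1}.$$
If $g,g'$ have height $h/2$, then for $i=0,1$,
\begin{equation}\label{move}
d(gq_i,g'q_i)\le c\sigma_h\quad\Longrightarrow\quad|\mu_i(g)-\mu_i(g')|\le C\log N.
\end{equation}
This follows from Lemma \ref{l3}(b) when $\sigma_h/r$ exceeds a large constant, and from Lemma \ref{l1} otherwise.

Since $D\rho\in C^\alpha$, for $Y\in\g$, $i=0,1$, and $q$ within Euclidean distance $R$ of $O$, we have
\begin{equation}\label{der}
\left|\frac d{d\tau}\Big|_{\tau=0}\rho\big(\exp(\tau\Ad_{q_i}Y)\,q\big)-Y\rho(q_0)\right|\le C_0R^\alpha|Y|,
\end{equation}
with $C_0\ge1$. The translations used below move points by a Euclidean distance at most $Ch_1R^{-\alpha}\ll R$, so \eqref{der} applies to all of them.

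\smallskip

\emph{Case 1: $Y\rho(q_0)\ge2C_0R^\alpha$ for some unit vector $Y\in V_1\oplus V_2$.} Then $g_\tau=\exp(\tau\Ad_{q_0}Y)$ has height $\tau R^\alpha$, and $g_\tau q_0=q_0e^{\tau Y}$. We reach height $r^3$ with $\tau\le r^2$, and by Lemma \ref{l1} this changes $\mu_0$ by at most $C$. By \eqref{move}, passing from height $h$ to $2h$ changes $\mu_0$ by at most
$$C(1+R^{-\alpha}h\sigma_h^{-2})\log N\le C\ell^{-1}r^{\alpha-1}\log N.$$

\smallskip

\emph{Case 2: there is no such $Y$.} As $q_0$ is close to $\p\Omega$, there is $T\in V_3$ with $|T|\le C$ and $T\rho(q_0)=2$. Then $e^{hT}$ has height $h$, and again reaching height $r^3$ changes $\mu_0$ by at most $C$.

Since $G$ is medium-fat, the maps $[Y,\cdot\,]:V_2\to V_3$ have uniformly bounded right inverses for unit vectors $Y\in V_1$. By \eqref{pair} we can choose $Z\in V_2$ such that
$$\Ad_{q_1}Z-\Ad_{q_0}Z=[\pi(q_1)-\pi(q_0),Z]=T,\qquad|Z|\le C/\ell.$$
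Let $\tau=ch\ell R^{-\alpha}$, and let $n$ run through the two segments
$$hT\ \longrightarrow\ hT+\tau\Ad_{q_1}Z\ \longrightarrow\ (h+\tau)T$$
in the abelian algebra $V_2\oplus V_3$. By \eqref{der}, if $c$ is small then $e^n$ has height $h/2$ throughout.

On the first segment $e^nq_1$ follows the flow of $Z$, and we apply \eqref{move} to $\mu_1$. On the second $e^nq_0$ follows the flow of $-Z$, and we apply \eqref{move} to $\mu_0$. We switch between $\mu_0$ and $\mu_1$ by \eqref{pair}. Thus
$$|\mu_0(e^{(h+\tau)T})-\mu_0(e^{hT})|\le6k+C(1+\tau\ell^{-1}\sigma_h^{-2})\log N.$$
After $CR^\alpha/\ell$ repetitions the height has doubled, and $\mu_0$ has changed by at most
$$CkR^\alpha\ell^{-1}+C\ell^{-1}r^{\alpha-1}\log N.$$

\smallskip

In both cases $C\log N$ doublings lead to height $h_1$. Moreover
$$kR^\alpha\ell^{-1}\le\Gamma R^{1+\alpha}=N^{1+3\eps-\alpha^2/8},\qquad\ell^{-1}r^{\alpha-1}\le C\Gamma r^\alpha\le CN^{1+3\eps-3\alpha/8}.$$
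Both exponents are less than $1$, so the total change of $\mu_0$ is $o(N)$. This proves the Claim, and with it part (a).

\medskip

\textit{Step 4.} [Counterexample] Assume that $[\g,\g]$ is abelian. We write $p=e^ne^x$, with $n\in[\g,\g]$ and $x=\pi(p)$. Let $j\ge2$ and let $\lambda\ne0$ be a linear functional on $V_j$, extended by $0$ to the other layers. The function $t_0(p)=\lambda(n)$ satisfies $t_0(e^{n'}p)=t_0(p)+\lambda(n')$. Hence $X_it_0=A_i(x)$, where the $A_i$ are homogeneous polynomials of degree $j-1$, and
\begin{equation}\label{curl}
\p_iA_l-\p_lA_i=[X_i,X_l]t_0=\lambda(\Ad_{e^x}[X_i,X_l]).
\end{equation}
By adding to $t_0$ a polynomial in $x$ that vanishes at $0$, we can replace $A=\sum A_idx_i$ by any polynomial form with the same exterior derivative. We call the resulting function $t$. If $T\in V_j$ and $\lambda(T)=1$, then $t(e^{\tau T}p)=t(p)+\tau$.

Let $G$ fail to be medium-fat. We find $k\in\{1,2\}$, a unit vector $Y\in V_k$, and a nonempty group $y$ of the coordinates $x_i$, such that
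\begin{equation}\label{goh}
|Xt|\le C|y|^{k+1},\qquad y=0\ \text{ and }\ t=0\ \text{ along }\xi\mapsto e^{\xi Y}.
\end{equation}
If $s\ge4$ we take $j=4$, $t=t_0$, $y=x$, $k=2$ and any $Y$. If $s=3$, after a rotation there is $\lambda\ne0$ on $V_3$ that vanishes on $[X_1,V_2]$. We take $k=1$, $Y=X_1$ and $y=(x_2,\dots,x_m)$. By \eqref{curl} the coefficients of $dA$ are linear functions of $y$. Being closed, $dA$ equals $dx_1\wedge dP+dA'$, where $P$ is a quadratic form in $y$ and $A'$ is a $1$-form in $y$ with quadratic coefficients. We replace $A$ by $A'-P\,dx_1$ and obtain \eqref{goh}.

For $\Lambda$ large let
$$D=\{t>\Lambda|y|^2,\ |x_1|<2\}.$$
Let $u$ and $v$ be the Green potentials in $D$ of the indicator functions of $\{t>1\}$ and of a small fixed ball around $e^Y$, defined as increasing limits over bounded subsets of $D$. They are bounded by $2-x_1^2/2$, vanish on $\p D$, and are harmonic near $0$. Let $w$ be small and $h=\Lambda w^2$. The constants below do not depend on $\Lambda$.

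By \eqref{goh}, the balls of radius $w/2$ centered at $e^{hT}e^{\xi Y}$, $0\le\xi\le1$, lie in $D$. They give a Harnack chain of length $Cw^{-k}$, and $v\ge cw^2$ in $B_{w/4}(e^{hT}e^Y)$. Thus
$$v(e^{hT})\ge\exp(-Cw^{-k}).$$
If $p\in D$ and $t(p)\le2h$, then $|y(p)|\le2w$, so $|t-t(p)|\le Cw^{k+2}\le h$ in $B_{20w}(p)$. In this ball $D\subset\{|y|<2w\}$, hence $u=0$ on a fixed fraction of $B_{5w}(p)$. By \eqref{growth},
$$\sup_{\{t\le\tau\}}u\le(1-c)\sup_{\{t\le\tau+Cw^{k+2}\}}u,\qquad\tau\le2h.$$
Iterating from $\tau=h$ to $\tau=2h$ we obtain
$$u(e^{hT})\le C\exp(-c\Lambda w^{-k}).$$
For $\Lambda$ large, $v/u\to\infty$ along the points $e^{hT}\to0$. Near $0$ the boundary of $D$ is a smooth hypersurface, and $u,v>0$ in $D$. It remains to restrict $u,v$ to a small smooth domain $\Omega\subset D$ that agrees with $D$ near $0$. \qed

\section{Proof of Theorem \ref{T2}}

Step 1 proves part (a). In Steps 2--4 we construct a boundary with a sequence of grooves that widen away from the origin. Along each groove, the data at its wide end dominate the data above it.

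\medskip

\textit{Step 1.} For $N$ large define $r=r(N)$ by $N=C_1\omega(r)/r$, with $C_1$ large. By Lemma \ref{l3}(a), Lemma \ref{l4} applies with $h=r\omega(r)$. Iterating its conclusion, we see that $S_N$ is $(N,\theta(N))$-thin with
$$\theta(N)=CNr=CC_1\,\omega(r(N)).$$
Since $\omega$ is nondecreasing, $r(2N)\le r(N)/2$. The Dini condition now gives \eqref{goal}.

\medskip

\textit{Step 2.} [The domain] Assume that the integral diverges. Replacing $\omega(r)$ by a smooth average of $\omega(\sigma r)$ over $\sigma\in[1/2,1]$, we may suppose that $\omega$ is smooth, with $0\le r\omega'\le\omega/2$ and $r^2|\omega''|\le C\omega$.

We use the function $t$ from Step 4 of Section 3, with $j=2$. By \eqref{curl}, $dA$ is a nonzero constant $2$-form. So there are orthonormal coordinates $(x,y)\in\R^{m-n}\times\R^n$ on $V_1$ in which we can take
$$A=\sum_{i=1}^nb_iy_i\,dx_i,\qquad b_i>0.$$
Thus $Xt$ points in the $x$ directions, and $c|y|\le|Xt|\le C|y|$.

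Let $J$ be a large integer and $\eta=8^{-J}$. Define $W$ on $(-\infty,0]$ by
$$\eta\int_{W(\xi)}^1\frac{\omega(r)}r\,dr=-\xi.$$
This is possible because the integral diverges. We have $W'=W/(\eta\,\omega(W))$. As $\xi\to-\infty$, both $W$ and $W'$ tend to $0$, while $W'/W\to\infty$. For $j\ge j_0$ large and $|x_1|\le2$ set $w_j(x_1)=W(x_1-j)$. Then $w_{j+1}\le w_j/8$, $w_j'\le1$ and $|w_j''|\le1/w_j$.

Fix $0\le\phi\in C_c^\infty(1,8)$, convex on $[2,7]$, with $\phi=0$ on $[3,6]$ and $\phi(2)=\phi(7)=1$. Define
$$f=\sum_{j\ge j_0}w_j\,\omega(w_j)\,\phi(|y|/w_j),\qquad\rho=t-f,\qquad D=\{\rho>0,\ |x_1|<1\}.$$
The terms of the sum have disjoint supports, and
$$|D^if|\le C|y|^{1-i}\omega(|y|),\qquad i=0,1,2.$$
Hence $f\in C^{1,\omega}$.

Let $u$ and $v$ be the Green potentials in $D$ of the indicator functions of $\{t>1\}$ and $\{x_1>1/2\}$. They are positive, bounded by $1$, harmonic near $0$, and they vanish on $\p D$. We show that $u/v\to0$ along a sequence of points tending to $0$. Part (b) then follows by restriction to a small $C^{1,\omega}$ domain that agrees with $D$ near $0$.

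From now on we fix $j$ and write
$$w=w_j(x_1),\qquad N=\omega(w)/w,\qquad\text{so that}\quad w'=1/(\eta N).$$
Constants will not depend on $J$, provided that $j$ is large depending on $J$. Note that $N\ge cw^{-1/2}$.

\medskip

\textit{Step 3.} We show that if $p\in D$ satisfies $2w\le|y|\le7w$, $t\le1$ and $-1/2\le x_1\le1-10w(1)$, then
\begin{equation}\label{low}
v(p)\ge e^{-C\eta N}\rho(p)^C,
\end{equation}
with $N$ evaluated at $p$.

Convexity gives $\phi\le|\phi'|$ on $[2,7]$. Therefore $|\p_{x_1}f|\le9w'|\nabla_yf|$ where $2w\le|y|\le7w$, and $w'$ is small. From $p$ we follow, for time $3w(p)$, the horizontal curve whose velocity is the sum of $Xt/|Xt|$ and of the unit radial vector in $y$ pointing towards $\{|y|=4.5\,w(p)\}$. We drop the second term once that set is reached. Along this curve
$$\dot\rho\ge c(w+|\nabla_yf|)\ge c|X\rho|.$$
The second horizontal derivatives of $\rho$ are at most $CN$ within distance $cw$ of the curve. So the reciprocal of the distance to $\p D$ is at most
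$$C\big(w^{-1}+|X\rho|/\rho+\sqrt{N/\rho}\,\big).$$
Integrating in time, we see that the curve is covered by a Harnack chain of length $C(\sqrt N+|\log\rho(p)|)$. At its end $t\ge cw^2$ and $4w<|y|<5w$.

Next, if $x_1<3/4$, we increase $x_1$ at unit speed up to $3/4$, and move $y$ radially so that $|y|/w$ stays constant. We add the central vector $CwT$ to the velocity, in order to preserve $t\ge cw^2$. The balls of radius $cw$ centered on this curve lie in $D$. They give a chain of length at most
$$C+C\int\frac{dx_1}w\le C+C\eta\int_{w(p)}^1\frac{\omega(r)}{r^2}\,dr\le C\eta N.$$
In the last ball $v\ge cw^2$. Since $\sqrt N+|\log w|\le\eta N$ for $j$ large, we obtain \eqref{low}.

\medskip

\textit{Step 4.} Let $r_k=2^{-k}w(1)$, and define $a_k$ by $w(a_k)=r_k$. Set
$$N_k=\omega(r_k)/r_k,\qquad\tau_k=4^{-J}r_k\,\omega(r_k).$$
Then $a_0=1$ and $\sqrt2N_k\le N_{k+1}\le2N_k$. The gap $a_k-a_{k+1}$ is comparable to $\eta\,\omega(r_k)$, which is small but much larger than $r_k$. In the groove $D\cap\{2w<|y|<7w\}$ we consider the sets
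$$E_k=\{a_{k+J}<x_1<a_k,\ t<\tau_k\},\qquad\Sigma_k=\{x_1=a_k,\ t\le\tau_k\}.$$
We prove by induction, up to the first $k$ with $a_k\le0$, that
\begin{equation}\label{ind}
u\le M_kv\quad\text{in }E_k\cap\{d(\cdot,\Sigma_k)<r_k\},\qquad M_k=\sum_{0\le i<k}e^{-\eta N_i}.
\end{equation}
For $k=0$ there is nothing to prove, since $\Sigma_0$ is empty.

Assume \eqref{ind} for some $k$ with $a_k>0$. For $x_1\ge a_{k+J}$ we have $w\,\omega(w)\ge2\tau_k$, so $E_k$ stays away from $\{|y|=2w\}$ and $\{|y|=7w\}$. Hence
$$z=(u-M_kv)^+1_{E_k}\le1$$
is admissible in $U=\{x_1>a_{k+J},\ t<\tau_k\}$.

Let $q\in E_k$ and $w=w(q)$. The function $z$ vanishes on a fixed fraction of $B_{10w}(q)$. By \eqref{growth}, $z(q)\le(1-c)\sup_{B_{40w}(q)}z$ as long as this ball lies in $U$. In this ball $t$ varies by at most $Cr_k^2$. Also $\eta N$ varies by at most $C$, because $|(\eta N)'|\le1/w$.

In the set $U'=\{d(\cdot,\Sigma_{k+1})<r_k\}$ we have $t\le3\tau_k/4$ and $N\le4N_k$. To leave $U$ one must reach $t=\tau_k$ or $N=N_{k+J}\ge2^{J/2}N_k$. So, starting from $U'$, we can iterate at least
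$$c\min\{4^{-J}N_k,\ (2^{J/2}-4)\eta N_k\}\ge c\,2^{J/2}\eta N_k$$
times. This gives
\begin{equation}\label{small}
u-M_kv\le\exp(-c\,2^{J/2}\eta N_k)\quad\text{in }E_k\cap U'.
\end{equation}

It remains to bound the left side by a multiple of $v$. The layer $\{0<\rho<\beta\}$ meets each line in the direction $T$ in an interval of length $\beta$. It therefore fills at most half of any ball of radius $C\sqrt\beta$. By \eqref{low} and \eqref{growth}, for $N'\ge N^*:=C\eta N_k$ the set $E_k\cap U'\cap\{v<e^{-N'}\}$ is $(N',CN'e^{-cN'})$-thin. Since $N^*\ge c\eta r_k^{-1/2}$, the sum of these radii over $N'=2^iN^*$ is less than $r_k/2$.

We apply Lemma \ref{l2}(b) in $E_k$, on balls of radius $r_k/2$, to $u-M_kv$ divided by the right side of \eqref{small}. At the points of $E_k$ within distance $r_{k+1}=r_k/2$ of $\Sigma_{k+1}$ we get
$$u-M_kv\le2\exp\big((C-c\,2^{J/2})\eta N_k\big)\,v\le e^{-\eta N_k}v,$$
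if $J$ is large enough. This proves \eqref{ind} for $k+1$.

For the first $k$ with $a_k\le0$, continuity gives $u\le Ce^{-\eta N_0}v$ on $\Sigma_k$. As $j\to\infty$, we have $N_0\to\infty$ and the distance from $\Sigma_k$ to the origin tends to $0$. \qed

\section{Some extensions}

In both counterexamples $u$ and $v$ vanish continuously on the boundary near $0$, so the failure is not caused by irregular points. By \eqref{growth} it is enough to see that the complement of $D$ has positive lower density at each such boundary point. In Section 3 the points with $y\ne0$ are noncharacteristic, and at the other points $|t|\le Cr^3$ in $B_r$. In Section 4 the complement contains, near each boundary point, the negativity set of a smooth function that vanishes there and has nonzero derivative along $T\in V_2$. This function is $\rho$ if $y\neq0$ and $t$ if $y=0$. Its first nonzero homogeneous Taylor term takes negative values, which gives the density.

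The counterexamples also lift to larger groups. If $H\subset[G,G]$ is a homogeneous normal subgroup, then harmonic functions on $G/H$ pull back to harmonic functions on $G$. Taking $G/H$ of step two, we see that the boundary Harnack principle fails in a $C^1$ domain of \emph{every} nonabelian Carnot group. Thus one cannot take $\alpha=0$ in Theorem \ref{T1}(a).

Taking for $H$ the second derived subgroup, we obtain a smooth counterexample whenever $G/H$ is not medium-fat. This covers all free Carnot groups of step at least three, and all Carnot groups with two generators and step at least three. We do not decide the remaining groups of step $s\ge4$. In step three our argument uses the translation invariance of $\Delta$, and it does not cover measurable coefficients.

\begin{thebibliography}{CFMS}

\bibitem[AS]{AS} A. Agrachev, A. Sarychev, \emph{Sub-Riemannian metrics: minimality of abnormal geodesics versus subanalyticity}, ESAIM Control Optim. Calc. Var. 4 (1999).

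\bibitem[Ai1]{Ai1} H. Aikawa, \emph{Extended Harnack inequalities with exceptional sets and a boundary Harnack principle}, J. Anal. Math. 124 (2014).

\bibitem[Ai2]{Ai2} H. Aikawa, \emph{Intrinsic ultracontractivity via capacitary width}, Rev. Mat. Iberoam. 31 (2015).

\bibitem[Ai3]{Ai3} H. Aikawa, \emph{Construction of a domain that fails the global boundary Harnack principle via the Helmholtz equation}, J. Lond. Math. Soc. 93 (2016).

\bibitem[An]{An} A. Ancona, \emph{Principe de Harnack \`a la fronti\`ere et th\'eor\`eme de Fatou pour un op\'erateur elliptique dans un domaine lipschitzien}, Ann. Inst. Fourier 28 (1978).

\bibitem[BBB]{BBB} R. Ba\~nuelos, R. Bass, K. Burdzy, \emph{H\"older domains and the boundary Harnack principle}, Duke Math. J. 64 (1991).

\bibitem[BM]{BM} M. Barlow, M. Murugan, \emph{Boundary Harnack principle and elliptic Harnack inequality}, J. Math. Soc. Japan 71 (2019).

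\bibitem[BB]{BB} R. Bass, K. Burdzy, \emph{A boundary Harnack principle in twisted H\"older domains}, Ann. of Math. 134 (1991).

\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

\bibitem[CDG]{CDG} L. Capogna, D. Danielli, N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993).

\bibitem[CG]{CG} L. Capogna, N. Garofalo, \emph{Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[Da]{Da} B. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977).

\bibitem[DS1]{DS1} D. De Silva, O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020).

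\bibitem[DS2]{DS2} D. De Silva, O. Savin, \emph{On the boundary Harnack principle in H\"older domains}, arXiv:2005.03079.

\bibitem[J]{J} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem[LS]{LS} J. Lierl, L. Saloff-Coste, \emph{Scale-invariant boundary Harnack principle in inner uniform domains}, Osaka J. Math. 51 (2014).

\bibitem[MM1]{MM1} R. Monti, D. Morbidelli, \emph{Regular domains in homogeneous groups}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[MM2]{MM2} R. Monti, D. Morbidelli, \emph{Non-tangentially accessible domains for vector fields}, Indiana Univ. Math. J. 54 (2005).

\bibitem[W]{W} J.-M. Wu, \emph{Comparisons of kernel functions, boundary Harnack principle and relative Fatou theorem on Lipschitz domains}, Ann. Inst. Fourier 28 (1978).

\end{thebibliography}

\end{document}
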